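\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Cb}{\mathsf{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cin}{\chi_{\mathrm{in}}}
\newcommand{\cout}{\chi_{\mathrm{out}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Polaron formation]{Formation of a strongly coupled polaron from the vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fr\"ohlich dynamics can turn a bare electron into a strongly coupled polaron within one phonon period. The initial state contains no phonons. With probability at least an inverse power of $\ln\alpha$, where $\alpha$ is the coupling constant, the electron digs a well containing of the order of $\alpha^2$ phonons. This well follows a universal solution of the adiabatic Landau--Pekar equations, which emerges self-similarly from zero. In particular, the expected number of phonons is $\alpha^{2-o(1)}$. A seed of slightly more than $\ln\ln\alpha$ phonons produces such a phonon cloud with probability tending to one. No cut-offs are imposed.
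\end{abstract}

\maketitle

\section{Introduction and main result}

In 1933 Landau \cite{La} suggested that an electron can trap itself in the deformation that it creates in a perfect crystal. The standard model for this effect is Fr\"ohlich's Hamiltonian \cite{Fr}. In the strong coupling units of Frank and Schlein \cite{FS} it reads
$$
H = p^2+\Phi(x)+\N\,,\qquad
\Phi(x)=\int_{\R^3}\frac{dk}{|k|}\left(e^{-ik\cdot x}a_k+e^{ik\cdot x}a_k^*\right),\qquad
\N=\int_{\R^3}dk\,a_k^*a_k\,.
$$
It acts in $L^2(\R^3)\otimes\mathcal F$, where $\mathcal F$ is the bosonic Fock space over $L^2(\R^3)$ with vacuum $\Omega$, and $[a_k,a_{k'}^*]=\alpha^{-2}\delta(k-k')$. Thus the number of phonons is $\alpha^2\N$. The method of Lieb and Yamazaki \cite{LY} (see \cite[Lemmas 6 and 7]{FS}) gives, for every $b>0$,
\begin{equation}\label{eq:ly}
\pm\Phi(x)\leq 64\pi b^{-1}p^2+\tfrac12\N+16\pi b+\alpha^{-2}\,,
\end{equation}
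so $H$ is defined on the form domain of $p^2+\N$. We write
$$
\Psi(t)=e^{-i\alpha^2tH}\Psi\,.
$$
With this convention the period of the free phonons is $2\pi$.

The static properties of $H$ for $\alpha\to\infty$ are by now well understood. Pekar's formula for the ground state energy was proved in \cite{DV,LT}, and the formula of Landau and Pekar \cite{LP} for the effective mass in \cite{BS,Br}. In Pekar's picture $p^2$ and $\N$ are of order one, so that a polaron contains of the order of $\alpha^2$ phonons.

The rigorous study of the dynamics began with \cite{FS}, where it is shown that a coherent phonon field is frozen for $t\ll\alpha^{-2}\ln\alpha$. Frank and Gang \cite{FG} derived the Landau--Pekar equations for $t\ll\alpha^{-1}$. Times $t\ll1$ were reached in \cite{Gr,LRSS} and times of order one in \cite{Mi,LMRSS}; see also \cite{FRS}. These last works assume that the electron starts in the ground state of a well with a spectral gap of order one. In other words, the polaron is present from the beginning.

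Here we ask how the polaron comes into being. Physicists have long argued that no barrier opposes self-trapping in a polar medium \cite{MS}, and the process is now simulated from first principles \cite{GH}. We know of no proof that it takes place under the Fr\"ohlich dynamics. The following consequence of our main result says that it does.

\begin{theorem}\label{mainintro}
There is a universal constant $C$ with the following property. Let $\psi\in H^1(\R^3)$ be normalized, let $\Psi=\alpha^{-3/2}\psi(\cdot/\alpha)\otimes\Omega$ and let $0<t<2\pi$. Then, for all sufficiently large $\alpha$,
$$
(\ln\alpha)^{-C}\leq\langle\Psi(t),\N\Psi(t)\rangle\leq C
\qquad\text{and}\qquad
(\ln\alpha)^{-C}\leq\langle\Psi(t),p^2\Psi(t)\rangle\leq C\,.
$$
\end{theorem}

In Fr\"ohlich's original units (see the appendix) the initial state is $\psi\otimes\Omega$, independent of $\alpha$. After an arbitrarily short fixed time, both the number of phonons and the kinetic energy have expectation $\alpha^{2-o(1)}$. This is the same power of $\alpha$ as in Pekar's polaron.

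We can also identify the polaron that is formed. For a real potential $w$ let $h_w=-\Delta-w$ and $e_w=\inf\spec h_w$. If $e_w<0$, let $\psi_w$ be the positive normalized ground state and $\rho_w=\psi_w^2$. Let $\Cb$ be the operator with kernel $\Cb(x,x')=4\pi^2|x-x'|^{-1}$. For $\phi\in L^2(\R^3)$ let $V_\phi$ be obtained from $\Phi$ by replacing $a_k$ with $\phi(k)$. We describe $\phi$ by the pair $(W,U)=(-V_\phi,V_{i\phi})\in\dot H^1\times\dot H^1$, for which
$$
\|\phi\|^2=(32\pi^3)^{-1}\left(\|\nabla W\|^2+\|\nabla U\|^2\right).
$$
In the adiabatic limit the Landau--Pekar equations become $U=\dot W$ and
\begin{equation}\label{eq:lp}
\ddot W+W=\Cb\rho_W\,.
\end{equation}
We shall see in Lemma \ref{radial} that \eqref{eq:lp} has exactly one radial solution with
$$
W_0=\dot W_0=0\qquad\text{and}\qquad e_{W_t}<0\quad\text{for}\ 0<t<2\pi\,.
$$
We denote the corresponding field by $\phi_t$ and put $\psi_t=\psi_{W_t}$. This solution is asymptotically self-similar. With
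$$
(D_tw)(x)=t^4w(t^2x)
$$
there are a profile $W_*$ and a constant $c_*>0$ such that $D_t^{-1}W_t\to W_*$ and $t^{-4}\|\phi_t\|^2\to c_*$ as $t\to0$.

The place where the polaron forms is random. Let $T_y$ be translation by $y$ and $\Phi(f)=\int f(x')\Phi(x')\,dx'$. Given $\delta>0$ and real $f_1,\dots,f_m\in C_c^\infty(\R^3)$, we introduce the bounded operator
$$
\mathcal A_t=\int_{\R^3}dy\ |T_y\psi_t\rangle\langle T_y\psi_t|\otimes
\one\Big(\max_i\Big|\Phi(T_yf_i)-\int V_{\phi_t}f_i\Big|\leq\delta\Big)\,.
$$
It tests whether, around some point $y$, the phonons produce the well $V_{\phi_t}$ and the electron is in its ground state. We can now state our main result.

\begin{theorem}\label{main}
There is a universal constant $C$ such that the following holds for all $0<t<2\pi$, $\delta>0$, $M>0$ and $f_1,\dots,f_m$.

\emph{(a)} Let $\Psi=\psi\otimes\Omega$ with $\|\psi\|=1$ and $\|\nabla\psi\|\leq M\alpha^{-2/3}$. Then, for all sufficiently large $\alpha$, uniformly in $\psi$,
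$$
\left\|\one\left(\N\geq\|\phi_t\|^2-\delta\right)\Psi(t)\right\|^2\geq(\ln\alpha)^{-C}
\qquad\text{and}\qquad
\langle\Psi(t),\mathcal A_t\Psi(t)\rangle\geq(\ln\alpha)^{-C}\,.
$$

\emph{(b)} Let $t_0=t_0(\alpha)\to0$ and $\alpha^2t_0^6/\ln\ln\alpha\to\infty$. Let $\Psi$ be the product of $\psi_{D_{t_0}W_*}$ and the coherent state with $(W,U)=(D_{t_0}W_*,0)$. Then
$$
\lim_{\alpha\to\infty}\left\|\one\left(\N\geq\|\phi_t\|^2-\delta\right)\Psi(t)\right\|=1\,.
$$
\end{theorem}

The mean number of phonons in the initial state of part (b) is a constant times $\alpha^2t_0^6$. Thus any number of phonons between $\ln\ln\alpha$ and $\alpha^2$ can serve as a seed.

Theorem \ref{mainintro} follows from part (a). Indeed, the conserved energy is $O(\alpha^{-2})$, so \eqref{eq:ly} with $b=128\pi$ gives the upper bounds. The lower bound on $\N$ is immediate, and optimizing $b$ in \eqref{eq:ly} gives $\langle\N\rangle\leq C\langle p^2\rangle^{1/2}+O(\alpha^{-2})$.

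We do not claim that a bare electron follows $\phi_t$ with probability close to one, and we say nothing about the rest of the wave function. It is an \emph{open problem} whether $(\ln\alpha)^{-C}$ can be replaced by a positive constant.

Let us explain the idea of the proof. At a small time $t$ the well $W_t$ has width $t^{-2}$ and depth $t^4$. On this length scale the vacuum fluctuations of $\Phi$ have size $t/\alpha$, and the role of Planck's constant is played by $\hbar=\alpha^{-2}t^{-5}$. At $t\approx\alpha^{-1/3}$ the well is no deeper than a vacuum fluctuation, and yet $\hbar\approx\alpha^{-1/3}$ is already small. So the vacuum itself supplies seeds, as in Lifshitz's theory of band tails \cite{Li}, and these seeds evolve classically. The logarithm in the theorem is the price for excluding competing wells within tunneling distance.

The seed has to be followed over about $\ln\alpha$ scales, starting from noise whose relative size does not tend to zero. A Gronwall argument would lose a power of $\alpha$. Instead we prove, in Section \ref{sec:stab}, that the self-similar solution is asymptotically stable modulo translations. In Sections \ref{sec:quant} and \ref{sec:proof} we turn this into a chain of inequalities between positive observables, one for each scale, along which the quantum errors are added rather than multiplied.

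Several tools are borrowed. A self-similar well carrying a bound state appears in Zakharov's theory of Langmuir collapse \cite{Za}. Our Wronskian arguments are of the kind used in \cite{BGM}, and positivity in each angular momentum sector was used for Pekar's functional in \cite{Le}. For monotone kernels see \cite{Ka}, for adiabatic correctors \cite{Te}, for exact coherent state equations under linear coupling \cite{DGS}, and for quantization on Wiener spaces \cite{AJN}.


\section{Ground states and radial solutions}

\subsection{The operator $h_w$}

We need a space of potentials which contains, locally, the vacuum fluctuations of $\Phi$. Let $q\geq8$ be an even integer and let $X$ consist of the real distributions $w=(1-\Delta)f$ with
$$
\|w\|_X^q=\|f\|_q^q+\sum_{j=1}^3\|\partial_jf\|_q^q<\infty\,.
$$
For $Y=(w,u)\in X^2$ we put $\|Y\|^q=\|w\|_X^q+\|u\|_X^q$. Later $q$ will depend on $\alpha$, and \emph{all constants are independent of $q$}.

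The kernel of $(1-\Delta)^{-1}$ and its gradient lie in $L^1\cap L^{6/5}$. Young's inequality and the product rule therefore give
\begin{equation}\label{eq:x1}
\|w\|_X\leq C\|w\|_s\quad(6\leq s\leq q)\,,\qquad
\|\theta w\|_X\leq C\|\theta\|_{W^{2,\infty}}\|w\|_X\,.
\end{equation}
In particular $\dot H^1\subset X$. Also $\||x|^{-1}\|_X\leq C$, since in this case $f=(1-e^{-|x|})/|x|$. From $wg=fg-\nabla\cdot(g\nabla f)+\nabla f\cdot\nabla g$ and Sobolev's inequality we get
\begin{equation}\label{eq:x2}
\|wg\|_{W^{-1,s}}\leq C\|w\|_X\|g\|_{W^{1,s}}\qquad(s=2,4)\,.
\end{equation}
Finally, $D_t^{-1}w=t^{-4}\tilde f-\Delta\tilde f$ with $\tilde f=f(t^{-2}\cdot)$, and $\Delta(1-\Delta)^{-1}$ is convolution with a finite measure. Hence
\begin{equation}\label{eq:x3}
\|D_t^{-1}w\|_X\leq C(t^{-2}+t^{-4})\,t^{6/q}\|w\|_X\,.
\end{equation}

Let $R_w$ be the reduced resolvent of $h_w$ at $e_w$, and let $P_w=|\psi_w\rangle\langle\psi_w|$.

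\begin{lemma}\label{gs}
Let $\mathcal K\subset\dot H^1$ be compact, with $e_w<0$ for all $w\in\mathcal K$. There are $\epsilon_0,\kappa>0$ such that, with $\mathcal W^\pm=e^{-\kappa\langle x\rangle}W^{\pm1,4}$, the maps
$$
w\mapsto e_w\in\R\,,\qquad w\mapsto\psi_w\in\mathcal W^+\,,\qquad w\mapsto R_w\in\mathcal B(\mathcal W^-,\mathcal W^+)
$$
are smooth on $\{\dist_X(w,\mathcal K)<\epsilon_0\}$, with bounded derivatives of every order.
\end{lemma}

\begin{proof}
Let $w\in\mathcal K$. For small $\kappa$ we have $e^{\kappa\langle x\rangle}\psi_w\in H^2\subset W^{1,4}$, and $-\Delta-e_w$ is an isomorphism from $\mathcal W^+$ to $\mathcal W^-$. Multiplication by $w\in L^6$ is compact between these spaces, by \eqref{eq:x1}, \eqref{eq:x2} and approximation. So $h_w-e_w+P_w$ is Fredholm of index zero, and it is injective because $\mathcal W^+\subset H^1$. By \eqref{eq:x2} with $s=4$, the implicit function theorem and a Neumann series give a smooth eigenpair and reduced resolvent in an $X$-ball around $w$. By \eqref{eq:x2} with $s=2$ this eigenpair remains the lowest one. Finitely many such balls cover $\mathcal K$.
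\end{proof}

It follows that $w\mapsto\Cb\rho_w\in\dot H^1$ is smooth on the same set, so \eqref{eq:lp} is an ordinary differential equation there. We also note the scaling relation $\Cb\rho_{D_tw}=t^{-2}D_t\Cb\rho_w$.

\subsection{The radial solution}

For a radial potential $w$ we define the enclosed charges
$$
M[w](r)=-r^2\partial_rw(r)\,,\qquad m[w](r)=M[\Cb\rho_w](r)=4\pi^2\int_{|x|<r}\rho_w\,.
$$
The potential of a finite measure with positive total mass always has $e_w<0$, as one sees with widely spread trial functions.

\begin{lemma}\label{mono}
Let $w$ and $\tilde w$ be radial, each either in $\dot H^1$ or a multiple of $|x|^{-1}$, with $e_w,e_{\tilde w}<0$. If $w$ is non-increasing, so is $\psi_w$. If $M[w]\leq M[\tilde w]$, then $\psi_{\tilde w}/\psi_w$ is non-increasing and $m[w]\leq m[\tilde w]$.
\end{lemma}

\begin{proof}
The functions $-r^2\partial_r\psi_w$ and $r^2(\psi_{\tilde w}\partial_r\psi_w-\psi_w\partial_r\psi_{\tilde w})$ vanish at $0$ and $\infty$. Their derivatives are $r^2\psi_w(w+e_w)$ and $r^2\psi_w\psi_{\tilde w}(\tilde w-w+e_{\tilde w}-e_w)$. Under the respective assumptions these can only change sign from positive to negative, so the two functions are non-negative. The last claim follows since both densities have mass one.
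\end{proof}

We rescale pairs $Y=(w,u)$ by
$$
Z_\nu Y=(D_\nu^{-1}w,\,\nu D_\nu^{-1}u)\,,\qquad\|Y\|_\nu=\|Z_\nu Y\|\,.
$$

\begin{lemma}\label{radial}
\emph{(i)} There is a radial $W_*\in\dot H^1$ with $e_{W_*}<0$ and
\begin{equation}\label{eq:ss}
D_tW_*=\int_0^t(t-s)\,\Cb\rho_{D_sW_*}\,ds\qquad\text{for all}\ t>0\,.
\end{equation}
We put $Y_*=(W_*,\partial_tD_tW_*|_{t=1})\in\dot H^1\times\dot H^1$.

\emph{(ii)} Equation \eqref{eq:lp} has a unique radial solution with $W_0=\dot W_0=0$ and $e_{W_t}<0$ for $0<t<2\pi$. Let $Y_t=(W_t,\dot W_t)$. As $t\to0$, $Z_tY_t\to Y_*$ in $\dot H^1\times\dot H^1$. The first spatial derivatives of $Z_tY_t$ converge in $X^2$ and the second ones are bounded in $X^2$.

\emph{(iii)} The solution $\tilde Y_t$ of $\ddot W=\Cb\rho_W$ with $\tilde Y_0=(W_*,0)$ exists for all $t\geq0$, and $Z_t\tilde Y_t\to Y_*$ in $\dot H^1\times\dot H^1$ as $t\to\infty$.
\end{lemma}

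\begin{proof}
Let either $k(s)=s$ and $t>0$, or $k(s)=\sin s$ and $0<t\leq1$. We have to solve
\begin{equation}\label{eq:volt}
M[W_t]=\int_0^tk(t-s)\,m_s\,ds\,,\qquad m_t=m[W_t]\,.
\end{equation}
By Lemma \ref{mono} this is a fixed point problem for an order preserving map of the family $(m_t)$. The iterates starting from $m_t=4\pi^2$ decrease. Let $\omega(r)=\min\{1,r^3\}$. The first iterate comes from a hydrogen atom and is at most $C\omega(t^2r)$.

For a lower barrier take $\underline m_t=2\pi^2\omega(t^2r/L)$. It produces a charge of at least $ct^2\omega(t^2r/L)$. This is a uniformly charged ball which, rescaled to unit radius, has charge $cL$. For large $L$ its ground state has at least half of its mass inside the ball. Since the density decreases, the image of $\underline m$ lies above $\underline m$. So the iterates stay above $\underline m$. The potentials converge in $\dot H^1$ by dominated convergence, and the limit is the largest solution of \eqref{eq:volt}.

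For $k(s)=s$ all iterates are functions of $t^2r$, so $m_t(r)=m_*(t^2r)$. This proves (i). For $k(s)=\sin s$ we have $\gamma s\leq k(s)\leq s$ on $[0,t]$ with $\gamma=t^{-1}\sin t$, and therefore
$$
m_*(\gamma t^2r)\leq m_t(r)\leq m_*(t^2r)\,.
$$
This gives $Z_tY_t\to Y_*$. Since $\rho_{W_s}\leq Cs^6$, the Laplacian of $Z_tY_t$ is bounded in $L^1\cap L^\infty$. Hence the second derivatives are bounded in $L^6$ and the first ones converge in $L^6$, which suffices by \eqref{eq:x1}.

Next, consider two solutions of \eqref{eq:volt} with additional terms $a_t$ and $\tilde a_t\geq a_t+c\,\omega$, $c>0$, on the right side of the first equation. If $M[W_t]/\omega$ and $M[\tilde W_t]/\omega$ are continuous in $t$ with values in $L^\infty$, then $M[W_t]\leq M[\tilde W_t]$ for all $t$. Indeed, as long as this inequality holds, Lemma \ref{mono} improves it by $c\,\omega$. In the applications below the continuity follows by comparison with the hydrogen atom.

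If $\tilde W$ is another solution as in (ii), this principle gives $M[\tilde W_{t+\tau}]\geq M[W_t]$ for $\tau>0$ and $t+\tau\leq1$. Letting $\tau\to0$ and using maximality we get uniqueness. In (iii) it gives
$$
M[D_tW_*]\leq M[\tilde W_t]\leq M[D_{t+2}W_*]\,,
$$
and then the same inequalities for $m$. This implies global existence and the stated convergence.

It remains to continue $W_t$ beyond $t=1$. The energy $\|\phi_t\|^2+e_{W_t}$ is conserved and $e_W\geq-C\|\nabla W\|^{4/3}$. So $Y_t$ and $\dot Y_t$ stay bounded and $Y_t$ has a limit at the end $T$ of its interval of existence. If $T<2\pi$, then $W_T=\int_0^T\sin(T-s)\Cb\rho_{W_s}\,ds$ is the potential of a finite measure with total mass $4\pi^2(1-\cos T)>0$. Hence $e_{W_T}<0$ and the solution continues.
\end{proof}

\subsection{The shape of the profile}\label{sec:shape}

In this subsection and in Subsections \ref{sec:l0}--\ref{sec:l1} we write $V=-W_*$ and drop the index $W_*$ from $e,\psi,\rho,h$ and $R$. By \eqref{eq:ss} and elliptic regularity $V$ and $\psi$ are smooth, $V$ increases strictly and $\partial_r\psi<0$ for $r>0$. We regard radial functions as functions of $z=r^2$, and a prime means $d/dz$. We choose the unit of length so that
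$$
\rho'(0)=-\rho(0)\,,\qquad\text{or equivalently}\qquad e-V(0)=3\,.
$$
This only changes the constant in $\Cb$, which will play no role.

Let $\bar\rho(z)=\frac32\int_0^1\tau^{1/2}\rho(\tau z)\,d\tau$ be the mean of $\rho$ over the ball of radius $r$, and let $\lambda=-\bar\rho'/\bar\rho$. We denote by $\E_z$ the expectation in the probability measure on $(0,1)$ which is proportional to
$$
(1-s)\,s^6\,\bar\rho(s^4z)\,ds\,.
$$
By \eqref{eq:ss} the total mass of this measure is a constant multiple of $V'(z)$. Since $\bar\rho$ decreases, $V$ is concave in $z$ and
\begin{equation}\label{eq:s4}
\E_zs^4\leq\E_0s^4=\tfrac{14}{33}<\tfrac49\,.
\end{equation}
The following two functions will serve as barriers,
$$
\xi_\sharp(z)=z+\frac{2(V(z)-e)}{V'(z)}\,,\qquad
\zeta_\sharp(z)=\frac{\int_{|x|<r}|x|^2\rho\,dx}{\int_{|x|<r}\rho\,dx}\,.
$$

\begin{lemma}\label{shape}
The function $\psi$ is log-convex in $z$. Moreover,
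\begin{gather}
0\leq\lambda\leq\tfrac35\,,\qquad0\leq z\lambda\leq\tfrac32\,,\qquad0\leq(z\lambda)'\leq\tfrac35\,,\label{eq:lambda}\\
\xi_\sharp\geq3z-8\,,\qquad\xi_\sharp'\geq3-\tfrac{28}{55}\min\{3,(4-z)_+\}\,,\label{eq:xi}\\
\zeta_\sharp(0)=0\,,\qquad0\leq\zeta_\sharp'\leq\tfrac58\,.\label{eq:zeta}
\end{gather}
\end{lemma}

\begin{proof}
Fix $r_0>0$ and let $\psi_0$ be the Gaussian with the same logarithmic derivative as $\psi$ at $r_0$. The Wronskian $r^2(\psi\partial_r\psi_0-\psi_0\partial_r\psi)$ vanishes at $0$, $r_0$ and $\infty$. Its derivative is $r^2\psi\psi_0$ times a convex function of $z$, because $V$ is concave. That function has a zero on either side of $r_0$ and is thus non-positive at $r_0$. This means that $(\ln\psi)''\geq0$ at $r_0$.

Consequently $\rho$ and $\bar\rho$ are log-convex, so $\lambda$ decreases from $\lambda(0)=\frac35$ and $(z\lambda)'\leq\frac35$. We have $z\lambda=\frac32(1-\rho/\bar\rho)$. Since $M[D_tW_*]$ increases with $t$, Lemma \ref{mono} shows that $\rho(\tau z)/\rho(z)$ is non-decreasing in $z$ for $\tau<1$. So $\bar\rho/\rho$ is non-decreasing, and \eqref{eq:lambda} follows.

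By \eqref{eq:s4} and \eqref{eq:lambda},
\begin{equation}\label{eq:b}
0\leq-V''/V'=\E_z\big[s^4\lambda(s^4z)\big]\leq b:=\tfrac{14}{55}\,.
\end{equation}
We claim that $V(4)>e$. Otherwise $V(4)-V(0)\leq3$, and concavity gives $V(z)-V(0)\leq\frac34z$ for $z\geq4$. For $z\leq4$ we use that $e^{bz}V'$ is non-decreasing and get
$$
V(z)-V(0)\leq3\,\frac{1-e^{-bz}}{1-e^{-4b}}\leq\frac34z+\frac32b\,.
$$
(If $\tau$ denotes the fraction, the last step is Hoeffding's inequality $e^{-bz}=1-\tau+\tau e^{-4b}\leq e^{-4b\tau+2b^2}$.) Comparison with the harmonic oscillator yields $3=e-V(0)\leq\frac32\sqrt3+\frac{21}{55}<2.99$, which is absurd.

Put $v=(V-e)/V'$. Concavity and $V(4)>e$ give $v\geq z-4$. From $V\leq V(0)+V'(0)z$ we get $3\leq3\sqrt{V'(0)}$, so $v(0)\geq-3$. Moreover $v'=1-vV''/V'$, which is at least $1-3b>0$ wherever $v\geq-3$. Hence $v\geq-3$ everywhere, and $v'\geq1-b\min\{3,(4-z)_+\}$. This proves \eqref{eq:xi}.

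Finally, let $n(z)=\int_0^z\tau^{1/2}\rho(\tau)\,d\tau$ and $a=\rho(z)/\bar\rho(z)=\frac23zn'(z)/n(z)$. Then $\zeta_\sharp=z-n^{-1}\int_0^zn$ and $\zeta_\sharp'=n'n^{-2}\int_0^zn$. Since $\rho$ decreases, $n(\tau)\leq n(z)(1-a+a(\tau/z)^{3/2})$ for $\tau\leq z$. Therefore $\zeta_\sharp'\leq\frac32a(1-\frac35a)\leq\frac58$.
\end{proof}


\section{Stability of the self-similar solution}\label{sec:stab}

We shall work with a localized version of \eqref{eq:lp}, namely
\begin{equation}\label{eq:cut}
\dot w=u\,,\qquad\dot u=-w+\theta\,\Cb\rho_w\,,
\end{equation}
where $0\leq\theta\leq1$ is a function on $\R^3$. The goal of this section is the following contraction property.

\begin{proposition}\label{step}
There are constants $\Lambda\geq8$ and $L_0,\delta_1,t_*>0$ with the following property. Let $0<\nu\leq t_*$, $0<\delta\leq\delta_1$ and $y\in\R^3$, and assume that $\theta(x)=1$ for $|x-y|\leq L_0\delta^{-2}\nu^{-2}$. If $\|Y(\nu)-T_yY_\nu\|_\nu\leq\delta$, then the solution $Y(\tau)$ of \eqref{eq:cut} exists for $\nu\leq\tau\leq\Lambda\nu$ and satisfies $\|Y(\tau)-T_yY_\tau\|_\nu\leq C\delta$. Moreover,
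$$
\|Y(\Lambda\nu)-T_{y'}Y_{\Lambda\nu}\|_{\Lambda\nu}\leq\delta/4
\qquad\text{for some $y'$ with}\ |y'-y|\leq\tfrac12(\Lambda\nu)^{-2}\,.
$$
\end{proposition}

The derivative of $w\mapsto\Cb\rho_w$ at $W_*$ is
$$
Kw=2\,\Cb\big(\psi\,R(w\psi)\big)\,.
$$
By Lemma \ref{gs} this is a compact operator from $X$ to $\dot H^1$. The proposition rests on the following spectral fact.

\begin{lemma}\label{modes}
Let $\re\sigma\geq0$ and let $0\neq w\in\dot H^1$ be a complex solution of
\begin{equation}\label{eq:mode}
w=\int_0^1(1-s)\,s^{2+\sigma}(Kw)(s^2\,\cdot)\,ds\,.
\end{equation}
Then $\sigma=2$ and $w=a\cdot\nabla W_*$ with $a\in\mathbb C^3$. For such a $w$ no $\tilde w\in\dot H^1$ satisfies
\begin{equation}\label{eq:jordan}
\tilde w=\int_0^1(1-s)\,s^4\,(K\tilde w+\ln s\ Kw)(s^2\,\cdot)\,ds\,.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{step} given Lemma \ref{modes}]
The linearization of $\ddot W=\Cb\rho_W$ around $D_tW_*$ is $\ddot w=t^{-2}D_tKD_t^{-1}w$. Let $S(t)$ be its propagator from time $1$ to time $t$, followed by $Z_t$. This is a group in the variable $\ln t$. Its generator differs by $B(w,u)=(0,Kw)$ from that of
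$$
S_0(t)(w,u)=\big(D_t^{-1}(w+(t-1)u),\,tD_t^{-1}u\big)\,.
$$
For $t\geq1$ the norm of $S_0(t)$ is at most $Ct^{-2}$ on $\dot H^1\times\dot H^1$ and, by \eqref{eq:x3}, at most $Ct^{-1/4}$ on $X^2$.

We use the following standard result \cite[Section V.3]{EN}. If a compact operator is added to the generator of an exponentially decaying $C_0$-semigroup, then the spectrum in $\{\re\sigma\geq0\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the new semigroup decays exponentially on the complementary spectral subspace. We apply it on $\dot H^1\times\dot H^1$. An eigenvector gives a solution $t^\sigma D_tw$ of the linearized equation which vanishes at $t=0$ together with its time derivative. Hence $w$ solves \eqref{eq:mode}. In the same way a Jordan block at $\sigma=2$ leads to \eqref{eq:jordan}. By Lemma \ref{modes} the unstable subspace is spanned by the $\partial_jY_*$, and $S(t)\partial_jY_*=t^2\partial_jY_*$.

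Since $B$ maps $X^2$ to $\dot H^1\times\dot H^1$, the formula $S(t)=S_0(t)+\int_1^tS(t/s)BS_0(s)\,ds/s$ now shows the following. For $Y\in X^2$ and $t\geq1$ there is an $a\in\R^3$ with
$$
|a|\leq C\|Y\|\,,\qquad\|S(t)Y-t^2a\cdot\nabla Y_*\|\leq Ct^{-c}\|Y\|\,.
$$
We fix $\Lambda\geq8$ such that $C\Lambda^{-c}\leq\frac18$.

We may assume that $y=0$. In the variables $s=\tau/\nu$ and $Z_\nu Y$ the term $-w$ in \eqref{eq:cut} becomes $-\nu^2w$, and by Lemma \ref{radial} the reference solution converges to the self-similar one as $\nu\to0$, uniformly for $1\leq s\leq\Lambda$. Near it we have $\Cb\rho_w\leq C\langle x\rangle^{-1}$, so \eqref{eq:x1} gives
\begin{equation}\label{eq:tail}
\|(1-\theta)\Cb\rho_w\|_X\leq CL^{-1/2}\qquad\text{if}\ \theta=1\ \text{on}\ \{|x|\leq L\}\,,\ L\geq1\,.
\end{equation}
Here $L=L_0\delta^{-2}$. By Lemma \ref{gs} and Gronwall's inequality on $[1,\Lambda]$ the solution exists, stays within $C\delta$ of the reference solution, and
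$$
\big\|Z_{\Lambda\nu}(Y(\Lambda\nu)-Y_{\Lambda\nu})-S(\Lambda)Z_\nu(Y(\nu)-Y_\nu)\big\|\leq C\big(\delta+L_0^{-1/2}+o_{\nu\to0}(1)\big)\delta\,.
$$
By Lemma \ref{radial}(ii), $Z_{\Lambda\nu}Y_{\Lambda\nu}+\Lambda^2a\cdot\nabla Y_*$ differs from $T_{-\Lambda^2a}Z_{\Lambda\nu}Y_{\Lambda\nu}$ by an error of the same form. It suffices to take $L_0$ large and $\delta_1,t_*$ small.
\end{proof}

It remains to prove Lemma \ref{modes}. By rotation invariance we may assume that $w$ is a radial function, again called $w$, times a spherical harmonic of degree $l$. Let $f$ and $u$ be the radial parts of $R(w\psi)$ and $Kw$. Let $h_l$ be the radial operator with angular momentum $l$, and put
$$
F=-\partial_rW_*\,,\qquad g=-\partial_r\psi\,,\qquad G=-\partial_r\Cb\rho\,.
$$
These three functions are positive, and
\begin{equation}\label{eq:transl}
F(r)=\int_0^1(1-s)s^4G(s^2r)\,ds\,,\qquad(h_1-e)g=F\psi\,.
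\end{equation}
For $l\geq1$ we have, with the constant $c_0$ defined by $G=c_0r^{-2}\int_0^r\tau^2\rho\,d\tau$,
\begin{equation}\label{eq:chain}
f=(h_l-e)^{-1}(w\psi)\,,\qquad
u(r)=\frac{c_0}{2l+1}\int_0^\infty\frac{\min\{r,\tau\}^l}{\max\{r,\tau\}^{l+1}}\,2\psi f\,\tau^2\,d\tau\,.
\end{equation}
Both kernels are positive and decrease with $l$. By elliptic regularity $\psi f$ is $O(r)$ at the origin, and it decays exponentially.

\subsection{The sector $l=0$}\label{sec:l0}

We compare with the time translation mode $w_+=\partial_tD_tW_*|_{t=1}$, for which
$$
M[w_+](r)=\int_0^1m_*(s^2r)\,ds\,,\qquad M[Kw_+]=2r\partial_rm_*\,.
$$
Since $M[Kw]=O(\min\{1,r^3\})$, equation \eqref{eq:mode} shows that $A=\sup|M[w]|/M[w_+]$ is finite. Differentiating the conclusion of Lemma \ref{mono} we see that the map $M[w]\mapsto M[Kw]$ preserves positivity. Thus $|M[Kw]|\leq2Ar\partial_rm_*$, and \eqref{eq:mode} gives
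$$
|M[w](r)|\leq A\int_0^1(1-s)\,s\,\partial_s\big(m_*(s^2r)\big)\,ds=A\int_0^1(2s-1)\,m_*(s^2r)\,ds\,.
$$
As $s^{-6}m_*(s^2r)$ decreases in $s$, the mean of $s$ with respect to $m_*(s^2r)\,ds$ is at most $\frac78$. Hence $A\leq\frac34A$ and $w=0$.

\subsection{The sectors $l\geq2$}

Here we compare with a shear. By \eqref{eq:chain}, $A=\sup|u|/(rG)$ is finite, and \eqref{eq:mode} and \eqref{eq:transl} give $|w|\leq ArF$. By Lemma \ref{shape}, $g/r=-2\psi'$ is non-increasing. Therefore
$$
(h_2-e)(rg)=rF\psi+2(g/r-\partial_rg)\geq rF\psi\,,
$$
and $|f|\leq Arg$. For $l=2$ and $f=rg$ an integration by parts shows that the integral in \eqref{eq:chain} gives $\zeta_\sharp G/r$, which is at most $\frac58rG$ by \eqref{eq:zeta}. Hence $A\leq\frac58A$ and $w=0$.

\subsection{The sector $l=1$}\label{sec:l1}

This case is more delicate, because the positive solution is now the growing translation mode. We divide it out and estimate derivatives. Put $w=F\xi$, $u=G\zeta$ and $\beta=2-\sigma$, so that $\re\beta\leq2$. Equations \eqref{eq:mode} and \eqref{eq:chain} become
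\begin{equation}\label{eq:loop}
\xi(z)=\E_z\big[s^{-\beta}\zeta(s^4z)\big]\,,\qquad\zeta=\mathcal P\xi\,,
\end{equation}
where $\mathcal P$ is the composition of the maps $\xi\mapsto f/g$ and $f/g\mapsto\zeta$. By \eqref{eq:chain}, $\partial_r(u/r)=O(r)$ at the origin and $\partial_r(r^2u)$ decays exponentially, and the same holds for $G$. So $\zeta$ is bounded and
$$
L=\sup_z|\zeta'(z)|\,,\qquad J=|\xi(0)-\zeta(0)|
$$
are finite. We shall show that $L=J=0$.

\emph{Step 1. The operator $\mathcal P$.} Both factors of $\mathcal P$ have positive kernels and, by translation invariance, preserve constants. Up to positive weights in each variable, both kernels have the form $f_0(\min\{r,\tau\})f_\infty(\max\{r,\tau\})$ with $f_0/f_\infty$ increasing. The ratio of such a kernel at $r_2$ and at $r_1<r_2$ is non-decreasing in $\tau$. Hence $\mathcal P$ is a Markov operator which preserves monotonicity.

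We claim that
\begin{equation}\label{eq:exact}
\mathcal P\xi_\sharp=\zeta_\sharp\,.
\end{equation}
Indeed, from \eqref{eq:transl} and $\partial_rg=-(V-e)\psi-2g/r$ we obtain
$$
(h_1-e)(r^2g)=r^2F\psi+4r(V-e)\psi+2g\,,\qquad(h_1-e)(r\psi)=2g\,.
$$
Since $F=2rV'$, the choice $w=F\xi_\sharp$ leads to $f=r^2g-r\psi$, that is, $2\psi f=-\partial_r(r^2\rho)$. Then \eqref{eq:chain} gives $u=c_0r^{-2}\int_0^r\tau^4\rho\,d\tau=G\zeta_\sharp$.

\emph{Step 2. The average over $s$.} Let $\mu=\E_0s^{-\beta}=56/((7-\beta)(8-\beta))$. Then $\xi(0)=\mu\zeta(0)$ and $J=|\mu-1||\zeta(0)|$. We have
$$
56\int_0^s(\tau^{-\beta}-\mu)(1-\tau)\tau^6\,d\tau=56\,(\mu-1)\,s^7I(s)\,,
$$
where
$$
I(s)=\frac{8-7s}{15}\int_s^1\tau^{-\beta-1}(1-\tau^{15})\,d\tau-\frac{s^{-\beta}}{15-\beta}\left(1-s-\frac{(8-7s)(1-s^{15})}{15}\right).
$$
In fact, both sides equal $\mu s^7((8-7s)(s^{-\beta}-1)-\beta(1-s)s^{-\beta})$. An integration by parts against $\bar\rho(s^4z)$ yields
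\begin{equation}\label{eq:parts}
\E_zs^{-\beta}-\mu=(\mu-1)\,\E_z\big[k(s)\,z\lambda(s^4z)\big]\,,\qquad k(s)=\frac{4s^4I(s)}{1-s}\,.
\end{equation}
The large parenthesis in $I$ is non-negative, because
$$
(8-7s)(1-s^{15})/(1-s)=8+s+\dots+s^{14}-7s^{15}
$$
increases to $15$ on $[0,1]$. So the modulus of each of the two terms of $I$ is largest at $\beta=2$. Adding these two bounds we find
$$
\frac{195}4|k(s)|\leq59s^2+\frac{11}2s^3-\frac{109}2s^4-2\sum_{j=5}^{16}s^j+14s^{17}
\leq\frac{247}4s^2-\frac{207}4s^4\leq\frac{247^2}{16\cdot207}<18.5\,.
$$
Thus $|k|\leq0.38$. By \eqref{eq:loop} and \eqref{eq:parts}, $\xi(z)-\xi(0)=\E_z\Theta(s,z)$ with
$$
\Theta(s,z)=s^{-\beta}\big(\zeta(s^4z)-\zeta(0)\big)+(\mu-1)\zeta(0)\,k(s)\,z\lambda(s^4z)\,.
$$
We have $\Theta(s,0)=0$ and, by \eqref{eq:lambda}, $|\partial_z\Theta|\leq Ls^2+0.228\,J$. By \eqref{eq:s4} the $L^2$-norm of this bound with respect to any $\E_z$ is at most
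$$
A=\tfrac23L+0.228\,J\,.
$$
Now $\xi'=\E_z\partial_z\Theta-\operatorname{Cov}_z(\Theta,s^4\lambda(s^4z))$. By \eqref{eq:lambda} the variable $s^4\lambda(s^4z)$ lies between $0$ and $\min\{\frac35,\frac3{2z}\}$, so its standard deviation is at most half of this number. We conclude that
\begin{equation}\label{eq:xibound}
|\xi(z)-\xi(0)|\leq Az\,,\qquad|\xi'(z)|\leq A\min\{1+\tfrac3{10}z,\tfrac74\}\,.
\end{equation}

\emph{Step 3. Closing the loop.} By \eqref{eq:xi} we have $z\leq(\xi_\sharp+8)/3$. Thus \eqref{eq:xibound}, \eqref{eq:exact} and $\zeta_\sharp(0)=0$ give
$$
J=\big|\mathcal P(\xi-\xi(0))(0)\big|\leq\tfrac83A\,.
$$
Hence $A\leq\frac23L+0.608A$, which implies $A\leq1.71L$.

On the other hand, \eqref{eq:xi} and \eqref{eq:xibound} give $|\xi'|\leq\frac89A\xi_\sharp'$. Indeed, the quotient of the two bounds is largest at $z=1$, where it equals $\frac{143}{162}A$. So $\frac89A\xi_\sharp-\re(\omega\xi)$ is non-decreasing for every $\omega\in\mathbb C$ with $|\omega|=1$. By Step 1 the same is true of $\frac89A\zeta_\sharp-\re(\omega\zeta)$, and \eqref{eq:zeta} yields
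$$
L\leq\tfrac89\cdot\tfrac58\,A\leq0.95\,L\,.
$$
Therefore $L=A=J=0$, and $\xi=\zeta$ is a constant. If it is not zero, then $\mu=1$, which forces $\beta=0$. This is the translation mode.

Finally, \eqref{eq:jordan} would lead to bounded real functions with $\tilde\xi(z)=\E_z[\tilde\zeta(s^4z)+\ln s]$ and $\tilde\zeta=\mathcal P\tilde\xi$. Then $\sup\tilde\zeta\leq\sup\tilde\xi\leq\sup\tilde\zeta+\E_0\ln s$, which is impossible. This proves Lemma \ref{modes}. \qed


\section{Quantization}\label{sec:quant}

\subsection{Finitely many modes}

Let $\gamma_j\in C_c^\infty(\R^3)$ be a real orthonormal basis of $\dot H^1$ for the scalar product $(16\pi^3)^{-1}\int\nabla f\cdot\nabla g$. Then $\sum_j\gamma_j\langle\gamma_j,f\rangle=\Cb f$ for $f\in L^{6/5}$. In the corresponding basis of phonon modes,
$$
-\Phi(x)=\sum_j\gamma_j(x)\hat w_j\,,\qquad\N=\frac12\sum_j\big(\hat w_j^2+\hat u_j^2-\alpha^{-2}\big)\,,\qquad[\hat w_j,\hat u_k]=i\alpha^{-2}\delta_{jk}\,.
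$$
Let $H_n=p^2+\N-\sum_{j\leq n}\gamma_j(x)\hat w_j$. The forms of $H_n$ and $H$ agree on the subspace in which the modes $j>n$ are empty. This subspace reduces $H_n$, and the union of these subspaces contains a form core for $H$. Hence $e^{-i\tau H_n}\to e^{-i\tau H}$ strongly. For the same reason \eqref{eq:ly} implies $H_n\geq\frac12(p^2+\N)-C$.

In this section and the next, $\Psi$ is the product of a normalized $H^1$ function and a coherent state. We put $\Psi_n(\tau)=e^{-i\alpha^2\tau H_n}\Psi$ and write $\langle\cdot\rangle_\tau$ for the expectation in $\Psi_n(\tau)$. Then $\langle p^2\rangle_\tau$ is bounded uniformly in $n$ and $\tau$. We denote by $o_n(1)$ a quantity which tends to zero as $n\to\infty$ for fixed $\alpha$ and $\Psi$. All other bounds will be uniform in $n$.

To control sums over modes we use the Gaussian field $\Gamma=\sum_jg_j\gamma_j$, where the $g_j$ are independent standard normal variables. Let $0\leq\theta\leq1$ be smooth and supported in a ball of radius $L\geq1$. By the Hardy--Littlewood--Sobolev inequality, $(1-\Delta)^{-1}\theta\Gamma$ and its gradient have bounded variance at each point, and this variance decays exponentially away from the ball. Integrating the $q$-th moments we get
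\begin{equation}\label{eq:gauss}
\big(\E\|\theta\Gamma\|_X^2\big)^{1/2}\leq C\sqrt q\,L^{3/q}\,.
\end{equation}
The partial sums obey the same bound and converge in this norm. If $\mathsf B$ is a bounded bilinear map from $X\times X$ to a Banach space, it follows that
\begin{equation}\label{eq:trace}
\sum_j\mathsf B[\theta\gamma_j,\theta\gamma_j]=\E\,\mathsf B[\theta\Gamma,\theta\Gamma]\,,
\end{equation}
and that the series converges uniformly for $\|\mathsf B\|\leq1$.

\subsection{The observables}

From now on $\alpha$ is large, $q$ is the smallest even integer above $\ln\ln\alpha$, and $\ell=(\ln\alpha)^2$. Let $0\leq\theta_0\leq1$ be smooth, equal to one for $|x|\leq2$ and zero for $|x|\geq3$. Given $\alpha^{-1/3}\leq t_1\leq1$, we put
$$
\theta(x)=\theta_0(t_1^2x/\ell)\,,\qquad\vartheta(x)=\theta(2x)\,.
$$
Note that $\theta=1$ on the support of $\vartheta$.

For $0<\nu\leq1$ let $\Op_\nu$ be the anti-Wick quantization in the first $n$ modes which is built from the Gaussian states with variance $\nu/(2\alpha^2)$ in $\hat w_j$ and $1/(2\nu\alpha^2)$ in $\hat u_j$. Its symbols take values in the operators on $L^2(\R^3)$, and it preserves operator inequalities. A function of $(w,u)\in X^2$ is regarded as a symbol by substituting $w=\theta\sum_{j\leq n}w_j\gamma_j$ and $u=\theta\sum_{j\leq n}u_j\gamma_j$. For $\chi:X^2\to[0,1]$ we define
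$$
\mathcal O_\nu(\chi)=\Op_\nu\big(\chi(w,u)\,\vartheta P_w\vartheta\big)\,.
$$

By \emph{units $\nu$} we mean the variables $\nu^2x$, $s=\tau/\nu$ and $Z_\nu Y$. The functions $\nu^{-1}\gamma_j(\nu^{-2}\cdot)$ are again an orthonormal basis, with coefficients $\nu^{-3}\hat w_j$ and $\nu^{-2}\hat u_j$. We keep the old names for all rescaled objects. Then $[\hat w_j,\hat u_j]=i\hbar$ and, up to a constant and the free modes, the evolution in $s$ is generated by
\begin{equation}\label{eq:scaled}
\frac1\hbar\Big(-\Delta-\sum_{j\leq n}\gamma_j(x)\hat w_j+\frac12\sum_{j\leq n}(\hat u_j^2+\nu^2\hat w_j^2)\Big)\,,\qquad\hbar=\alpha^{-2}\nu^{-5}\,.
\end{equation}
Moreover, $\Op_\nu(Q)$ is the Weyl quantization of $e^SQ$, where $S=\frac\hbar4\sum_{j\leq n}(\partial_{w_j}^2+\partial_{u_j}^2)$.

\subsection{Transport over one scale}

The next lemma combines an Egorov theorem with an adiabatic theorem. What matters is that its error is small in \emph{every} state.

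\begin{lemma}\label{transport}
Fix $T\geq1$ and a set $\mathcal K$ as in Lemma \ref{gs}. Let $\max\{\alpha^{-1/3},t_1/T\}\leq\nu\leq1$ and $0\leq s_1-s_0\leq T$, and work in units $\nu$. Let $\chi:X^2\to[0,1]$ have three bounded continuous derivatives. Assume that each solution of \eqref{eq:cut} which is in $\supp\chi$ at time $s_0$ exists on $[s_0,s_1]$ and satisfies there
$$
\|(w,u)\|\leq T\,,\qquad\dist_X(w,T_y\mathcal K)<\epsilon_0/2\quad\text{for some}\ |y|\leq3\nu^2t_1^{-2}\,.
$$
Let $\chi_s$ be the function which is constant along these solutions, with $\chi_{s_0}=\chi$, and zero elsewhere. Then, with $\epsilon=\alpha^{o(1)}\hbar\|\chi\|_{C^3}$,
$$
\big|\langle\mathcal O_\nu(\chi_{s_1})\rangle_{\nu s_1}-\langle\mathcal O_\nu(\chi)\rangle_{\nu s_0}\big|\leq\epsilon\int\langle\theta^2\rangle_\tau\,\mu(d\tau)+o_n(1)\,,
$$
where $\mu$ is a probability measure on $[\nu s_0,\nu s_1]$ which does not depend on $\Psi$ or $n$. Moreover, $\pm(\mathcal O_\nu(\chi)-\mathcal O_{\nu'}(\chi))\leq\epsilon\,\theta^2$ for $\nu/T\leq\nu'\leq\nu$.
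\end{lemma}

\begin{proof}
By Lemma \ref{gs} the flow and its inverse are smooth, with bounded derivatives, in a uniform neighborhood of the solutions in question. So $\|\chi_s\|_{C^3}\leq C\|\chi\|_{C^3}$, and
\begin{equation}\label{eq:liouville}
\partial_s\chi_s+\partial_w\chi_s[u]-\nu^2\partial_u\chi_s[w]+\partial_u\chi_s[\theta\Cb\rho_w]=0\,.
\end{equation}

Since \eqref{eq:scaled} is at most quadratic in the field, its commutator with a Weyl operator can be computed exactly. We pass to anti-Wick symbols by means of $e^{-S}w_je^S=w_j-\frac\hbar2\partial_{w_j}$ and the same formula for $u_j$. For a symbol $Q(s,w,u)$ the result is
$$
\frac d{ds}\big\langle\Op_\nu(\vartheta Q\vartheta)\big\rangle=\Big\langle\Op_\nu\Big(\vartheta(\mathcal DQ)\vartheta+\frac i\hbar[-\Delta,\vartheta]Q\vartheta+\frac i\hbar\vartheta Q[-\Delta,\vartheta]\Big)\Big\rangle\,,
$$
where, with sums over $j\leq n$ and with braces denoting the anticommutator,
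\begin{align*}
\mathcal DQ&=\frac i\hbar[h_w,Q]+\mathcal LQ-\frac\hbar2(1-\nu^2)\sum_j\partial_w\partial_uQ[\theta\gamma_j,\theta\gamma_j]\,,\\
\mathcal LQ&=\partial_sQ+\partial_wQ[u]-\nu^2\partial_uQ[w]+\frac12\sum_j\Big(\big\{\gamma_j,\partial_uQ[\theta\gamma_j]\big\}+i\big[\gamma_j,\partial_wQ[\theta\gamma_j]\big]\Big)\,.
\end{align*}
Between the two factors $\vartheta$ the multiplication operators $\gamma_j$ and $\theta\gamma_j$ are interchangeable.

The kernels of our symbols and of their derivatives will lie in the projective tensor product $\mathcal S$ of $T_y\mathcal W^+$ with itself. By \eqref{eq:x2}, \eqref{eq:trace} and the bound on $\langle p^2\rangle$, we may extend the sums to all $j$ at the cost of $o_n(1)$. The right side of \eqref{eq:gauss} is $\alpha^{o(1)}$, because $L\leq\alpha$ and $q\to\infty$.

The sums containing a multiplication by $\gamma_j$ are in fact bounded operators. Let $\mathsf L:X\to\mathcal S$ be bounded and linear, and let $\eta$ be a mollifier. The kernel of $\sum_j(\eta*\gamma_j)\mathsf L[\theta\gamma_j]$ at $(x,x')$ is that of $\mathsf L[\theta\,\Cb\eta(x-\cdot)]$. Since $\||x|^{-1}\|_X\leq C$ and $W^{1,4}\subset L^\infty$, it is bounded by
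\begin{equation}\label{eq:kernel}
C\|\mathsf L\|\,e^{-\kappa|x-y|-\kappa|x'-y|}\,.
\end{equation}
As the mollifier is removed, $\theta(\eta*\Gamma)\to\theta\Gamma$ in the norm of \eqref{eq:gauss}. So the kernel of $\vartheta\sum_j\gamma_j\mathsf L[\theta\gamma_j]$ obeys \eqref{eq:kernel} as well.

We now construct $Q$. Differentiating $[h_w,P_w]=0$ twice gives
$$
2\big[v,\partial_wP_w[v]\big]=\big[h_w,\partial_w^2P_w[v,v]\big]\qquad\text{for}\ v\in X\,.
$$
Let $\Sigma=\sum_j\partial_w^2P_w[\theta\gamma_j,\theta\gamma_j]$ and
$$
f=\chi_s\,\partial_w\psi_w[u]+\tfrac12b\,\psi_w\,,\qquad b(x)=(\partial_u\chi_s+i\partial_w\chi_s)[\theta\,\Cb(x,\cdot)]\,.
$$
The function $b$ is bounded. Between the factors $\vartheta$ we then have
$$
\mathcal L(\chi_sP_w)=\big(\partial_s\chi_s+\partial_w\chi_s[u]-\nu^2\partial_u\chi_s[w]\big)P_w+|f\rangle\langle\psi_w|+|\psi_w\rangle\langle f|+\tfrac i4\chi_s[h_w,\Sigma]\,.
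$$
Since $2\re\langle\psi_w,f\rangle=\partial_u\chi_s[\theta\Cb\rho_w]$, equation \eqref{eq:liouville} says that the first term cancels the component of $f$ along $\psi_w$. What is left equals $-i[h_w,Q_1]$, where
$$
Q_1=|iR_wf\rangle\langle\psi_w|+|\psi_w\rangle\langle iR_wf|-\tfrac14\chi_s\Sigma\,.
$$
For $Q=\chi_sP_w+\hbar Q_1$ we thus obtain
$$
\mathcal DQ=\hbar\,\mathcal LQ_1-\frac\hbar2(1-\nu^2)\sum_j\partial_w\partial_uQ[\theta\gamma_j,\theta\gamma_j]\,.
$$
This involves at most three derivatives of $\chi_s$. By Lemma \ref{gs}, \eqref{eq:trace} and \eqref{eq:kernel}, the operator norms of $\vartheta(\mathcal DQ)\vartheta$ and of $\hbar Q_1$ are at most $\epsilon$. The support of $\nabla\vartheta$ is at distance at least $c\ell$ from $y$, so the terms with $[-\Delta,\vartheta]$ are bounded by $\hbar^{-1}e^{-c\ell}\alpha^{o(1)}\|\chi\|_{C^3}\leq\epsilon$. All these operators are unchanged by multiplication with $\theta$ on both sides. Integration in $s$ gives the first claim, with $\mu$ made up of Lebesgue measure and two point masses at the endpoints.

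For the second claim note that $\Op_{a\nu}$ corresponds to $S=\frac\hbar4\sum_j(a\partial_{w_j}^2+a^{-1}\partial_{u_j}^2)$. We differentiate with respect to $a$ and use \eqref{eq:gauss} and \eqref{eq:trace} once more.
\end{proof}


\section{Proof of Theorem \ref{main}}\label{sec:proof}

We shall deduce the theorem from the following proposition, which connects a seed at time zero with the polaron at time $t$.

\begin{proposition}\label{mainprop}
There are universal constants $\Lambda_0\geq1$ and $c>0$ such that the following holds for every $\delta_0>0$ below a universal threshold. Let $0<t<2\pi$, let $\alpha^{-1/3}\leq t_0=t_0(\alpha)\to0$ and put $t_1=\Lambda_0t_0$. For large $\alpha$ there are functions $\cin,\cout:X^2\to[0,1]$ with these properties.

\emph{(i)} $\cin(Y)=1$ if $\|Z_{t_0}Y-(W_*,0)\|\leq\delta_0/2$, and $\cin(Y)=0$ if this norm exceeds $\delta_0$.

\emph{(ii)} If $\cout(Y)\neq0$, then $\|Y-T_yY_t\|\leq C_tt_0^c$ for some $|y|\leq2t_1^{-2}$.

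\emph{(iii)} There are a number $\nu\in[C_t^{-1},1]$ and a probability measure $\mu$ on $[0,t]$, both independent of $\Psi$ and $n$, such that
\begin{equation}\label{eq:mainprop}
\langle\mathcal O_\nu(\cout)\rangle_t\geq\langle\mathcal O_{t_0}(\cin)\rangle_0-\alpha^{-1/4}\int\langle\theta^2\rangle_\tau\,\mu(d\tau)-o_n(1)\,.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} given Proposition \ref{mainprop}]
We fix a small universal $\delta_0$.

\emph{Step 1. The final observable.} Let $n_t=\|\phi_t\|>0$ and choose $0<\epsilon<n_t/2$ with $(n_t-2\epsilon)^2\geq n_t^2-\delta$. For real $f,\tilde f\in C_c^\infty$ we have $\int(Wf+U\tilde f)=2\re\langle g,\phi\rangle$ with some $g\in L^2$, and the functions $g$ which arise in this way are dense. We pick one with $\|g\|=1$ and $2\re\langle g,\phi_t\rangle\geq2n_t-\epsilon$. Let $B_y=\int(wT_yf+uT_y\tilde f)$. By (ii),
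$$
\cout\leq\sum_y\one(B_y\geq2n_t-2\epsilon)\,,
$$
where $y$ runs through the $O(\alpha^2)$ points with $|y|\leq3t_1^{-2}$ of a fixed, sufficiently fine lattice.

The quantization $\hat B_y$ of $B_y$ has the form $a(g')+a^*(g')$ with $\|g'\|\leq1$. On functions of $B_y$ the map $\Op_\nu$ acts by a Gaussian smoothing of variance $O(\alpha^{-2})$, so
$$
\Op_\nu\big(\one(B_y\geq2n_t-2\epsilon)\big)\leq\one(\hat B_y\geq2n_t-3\epsilon)+e^{-c\alpha^2}\,.
$$
Let $\Pi=\one(\N<(n_t-2\epsilon)^2)$. Then $\|\hat B_y^j\Pi\|\leq2^j((n_t-2\epsilon)^2+j\alpha^{-2})^{j/2}$. Taking $j$ to be a small multiple of $\alpha^2$ we find $\|\Pi\Op_\nu(\cout)\Pi\|\leq e^{-c\alpha^2}$. Since $0\leq\Op_\nu(\cout)\leq1$, this implies
\begin{equation}\label{eq:out}
\mathcal O_\nu(\cout)\leq\theta^2\otimes\big(\one(\N\geq n_t^2-\delta)+\alpha^{-1}\big)\,.
\end{equation}
The right side does not depend on $n$, so after inserting it in \eqref{eq:mainprop} we can let $n\to\infty$.

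\emph{Step 2. The initial observable.} Let $R=\alpha t_0^3$ and use units $t_0$, in which $\hbar=t_0R^{-2}$. If $\Psi$ is the product of $\psi$ and the coherent state with rescaled field $(w_0,0)$, then
\begin{equation}\label{eq:in}
\lim_{n\to\infty}\langle\mathcal O_{t_0}(\cin)\rangle_0=\E\big[\cin(w,u)\,|\langle\vartheta\psi_w,\psi\rangle|^2\big]\,,\qquad(w,u)=\theta\,(w_0+\sigma\Gamma,\tilde\sigma\tilde\Gamma)\,.
\end{equation}
Here $\tilde\Gamma$ is an independent copy of $\Gamma$, and
$$
\sigma^2=\tfrac12(1+t_0)R^{-2}\,,\qquad\tilde\sigma^2=t_0\sigma^2\,.
$$
In these units $\theta$ is supported in a ball of radius $3\ell$, and $\ell^{3/q}\leq e^6$. By \eqref{eq:gauss},
\begin{equation}\label{eq:noise}
\E\|\theta(\sigma\Gamma,\tilde\sigma\tilde\Gamma)\|^2\leq CR^{-2}\ln\ln\alpha\,.
\end{equation}
Also $\|(1-\theta)W_*\|_X\to0$, as in \eqref{eq:tail}.

In case (b) we have $w_0=W_*$, and the right side of \eqref{eq:noise} tends to zero. So \eqref{eq:in} tends to one. Together with \eqref{eq:mainprop} and \eqref{eq:out} this proves (b).

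In case (a) we have $w_0=0$, and we define $t_0$ by $R^2=C_0\ln\ln\alpha$. For a large universal $C_0$ the noise in \eqref{eq:noise} has norm at most $\delta_0/4$ with probability at least $\frac12$. This event is symmetric. By the Cameron--Martin formula and Jensen's inequality, shifting $\sigma\Gamma$ by $W_*$ reduces its probability at most by the factor $\exp(-\|\nabla W_*\|^2/(32\pi^3\sigma^2))$. Hence
\begin{equation}\label{eq:cm}
\E\,\cin(w,u)\geq\tfrac12e^{-CR^2}\geq(\ln\alpha)^{-C}\,.
\end{equation}

\emph{Step 3. Averaging over translations.} We return to the original units and prove (a). If $\delta_0$ is small enough, Lemma \ref{gs} shows that on the support of $\cin$
$$
\Big|\int\vartheta\psi_we^{-ik\cdot x}\,dx\Big|\geq ct_0^{-3}\qquad\text{for}\ |k|\leq ct_0^2\,.
$$
Since $t_0^2\gg\alpha^{-2/3}$, this ball carries at least half of the momentum distribution of $\psi$. By Plancherel's theorem, $\int|\langle\vartheta\psi_w,T_{y'}\psi\rangle|^2dy'\geq ct_0^{-6}$. As $\|\theta\|_2^2\leq C\ell^3t_0^{-6}$, \eqref{eq:cm} gives
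\begin{equation}\label{eq:avg}
\int dy'\ \E\big[\cin\,|\langle\vartheta\psi_w,T_{y'}\psi\rangle|^2\big]\geq(\ln\alpha)^{-C_1}\|\theta\|_2^2
\end{equation}
with a universal $C_1$.

We apply \eqref{eq:mainprop} and \eqref{eq:out} to $T_{y'}\psi\otimes\Omega$, let $n\to\infty$ and then integrate over $y'$. The operators $H$ and $\N$ commute with joint translations of the electron and the phonons. So each factor $\theta^2$ turns into the number $\|\theta\|_2^2$, and
$$
\big\|\one(\N\geq n_t^2-\delta)\Psi(t)\big\|^2\geq(\ln\alpha)^{-C_1}-2\alpha^{-1/4}\,.
$$
This is the first inequality in (a).

For the second one let $r=(\ln\alpha)^{-C_1}$, so that $r\gg t_0^c$. Let $F_y$ be the indicator function of the set where $\max_i|\int(w-T_yW_t)T_yf_i|\leq\delta/2$. By (ii), for each point of $\supp\cout$ there is a ball of radius $r$ of values $y$ for which $F_y=1$ and $\|\psi_w-T_y\psi_t\|\leq Cr$. Therefore
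$$
\cout\,\vartheta P_w\vartheta\leq Cr^{-3}\int_{|y|\leq3t_1^{-2}}dy\ F_y\,|\vartheta T_y\psi_t\rangle\langle\vartheta T_y\psi_t|+Cr^2\theta^2\,.
$$
The operator $\Op_\nu(F_y)$ is a Gaussian smoothing of $F_y$ with variance $O(\alpha^{-2})$. Up to $O(\alpha^{-2})$ it is thus bounded by a fixed continuous function of the commuting fields which lies below the indicator function in $\mathcal A_t$. This bound converges strongly as $n\to\infty$.

We use it in place of \eqref{eq:out} and integrate over $y'$ as before. We have $\int|T_{y'}f\rangle\langle T_{y'}f|\,dy'\leq\|f\|_1^2$ for every $f$, and $\|(1-\vartheta)T_y\psi_t\|_1\leq e^{-c\ell}$. The result is
$$
(\ln\alpha)^{-C_1}-\alpha^{-1/4}\leq Cr^{-3}\big(\langle\Psi(t),\mathcal A_t\Psi(t)\rangle+\alpha^{-2}\big)+Cr^2\,.
$$
Here $C$ may depend on $t$, $\delta$ and the $f_i$. It is absorbed by one more power of $\ln\alpha$, and the proof is complete.
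\end{proof}

It remains to prove Proposition \ref{mainprop}. We take $\Lambda,L_0,\delta_1$ and $t_*$ from Proposition \ref{step}. The last two may be decreased, and we assume that $t_*\leq\min\{t,\Lambda^{-1}\}$. By Lemma \ref{radial}(iii) we can fix $\Lambda_0$ such that $\|Z_{\Lambda_0}\tilde Y_{\Lambda_0}-Y_*\|\leq\delta_1/8$. We put
$$
t_k=\Lambda^{k-1}t_1\,,\qquad\delta_k=2^{1-k}\delta_1\,,\qquad r_k=\sum_{j=1}^kt_j^{-2}\leq2t_1^{-2}\qquad(1\leq k\leq k_*)\,,
$$
where $k_*$ is the last index with $t_{k_*}\leq t_*$. Then $\delta_{k_*}\leq C_tt_0^c$ with $c=\ln2/\ln\Lambda$.

\subsection{Construction of the cut-offs}

Let $0\leq g\leq1$ be smooth, equal to one on $(-\infty,\frac12]$ and zero on $[1,\infty)$. Since $q$ is even, $\|Y\|^q$ is a polynomial. The function $g_\delta(Y)=g(\delta^{-q}\|Y\|^q)$ equals one for $\|Y\|\leq0.9\,\delta$, and its $j$-th derivative is bounded by $C(q/\delta)^j$. We define $\cin(Y)=g_{\delta_0}(Z_{t_0}Y-(W_*,0))$ and, with a large constant $C'$,
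$$
\chi^{(k)}(Y)=1-g\Big(C'\delta_k^{-3}t_k^6\int_{|y|\leq r_k}dy\ g_{\delta_k}\big(Z_{t_k}(Y-T_yY_{t_k})\big)\Big)\,.
$$
These functions have three properties.

First, on $\supp\chi^{(k)}$ we have $\|Y-T_yY_{t_k}\|_{t_k}\leq\delta_k$ for some $|y|\leq r_k$.

Second, $\chi^{(k)}(Y)=1$ if $\|Y-T_yY_{t_k}\|_{t_k}\leq\delta_k/2$ for some $|y|\leq r_k-\frac12t_k^{-2}$. Indeed, by Lemma \ref{radial}(ii) the integrand then equals one on a ball of radius $c\delta_kt_k^{-2}$.

Third, $\|\chi^{(k)}\|_{C^3}\leq Cq^3\delta_k^{-12}$ in units $t_k$. To see this, note that $\|T_yW_*-W_*\|_X\geq c$ for $|y|\geq1$, because $W_*$ decreases strictly. If $\delta_1$ and $t_*$ are small, the integrand is therefore supported in a set of diameter at most $t_k^{-2}$.

\subsection{The chain of inequalities}

On $[0,t_1]$ we use units $t_0$. As $\alpha\to\infty$, the term $t_0^2w$ and the error \eqref{eq:tail} vanish. So the solutions of \eqref{eq:cut} which start in $\supp\cin$ stay within $C\delta_0+o(1)$ of $\tilde Y_s$ for $0\leq s\leq\Lambda_0$. If $\delta_0$ is small, they arrive in the set $\|Y-Y_{t_1}\|_{t_1}\leq\delta_1/2$. Hence the transport of $\cin$ to time $t_1$ is bounded by $\chi^{(1)}$.

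On $[t_k,t_{k+1}]$ we use units $t_k$. Around any $y$ with $|y|\leq r_k$ we have $\theta=1$ on a ball of radius
$$
\ell\,t_1^{-2}=\ell\,\Lambda^{2k-2}t_k^{-2}\geq L_0\delta_k^{-2}t_k^{-2}\,.
$$
So Proposition \ref{step} applies. Since $\delta_k/4=\delta_{k+1}/2$, it shows that the transport of $\chi^{(k)}$ to time $t_{k+1}$ is bounded by $\chi^{(k+1)}$.

On $[t_{k_*},t]$ we use units $\nu=t_{k_*}\geq t_*/\Lambda$, and we define $\cout$ as the transport of $\chi^{(k_*)}$ to time $t$. This interval has bounded length, and the error \eqref{eq:tail} is $O(t_1)$. Property (ii) thus follows from Lemma \ref{radial}(ii) and Gronwall's inequality.

In each of the three cases the rescaled reference potentials lie in a fixed compact set $\mathcal K\subset\dot H^1$ on which $e_w<0$. The solutions stay within $\epsilon_0/2$ of its translates, provided that $\delta_1$ and then $\delta_0$ were chosen small and $\alpha$ is large. We apply Lemma \ref{transport} on each interval. At each time $t_k$ we use the positivity of the quantization to replace the transported cut-off by $\chi^{(k)}$, and then the last part of that lemma to pass from $\mathcal O_{t_{k-1}}$ to $\mathcal O_{t_k}$.

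Adding the resulting inequalities we obtain \eqref{eq:mainprop}, with $\alpha^{-1/4}$ replaced by
$$
\alpha^{o(1)}\sum_{k=0}^{k_*}\alpha^{-2}t_k^{-5}\,\delta_k^{-12}\leq\alpha^{o(1)}\alpha^{-2}t_0^{-5}\sum_{k\geq0}\big(2^{12}\Lambda^{-5}\big)^k\leq\alpha^{-1/3+o(1)}\,.
$$
Here we used $\Lambda\geq8$ and $t_0\geq\alpha^{-1/3}$. This proves Proposition \ref{mainprop}. \qed


\appendix

\section{Fr\"ohlich's units}

With the usual commutation relations $[a_k,a_{k'}^*]=\delta(k-k')$, the Fr\"ohlich Hamiltonian is
$$
\mathsf H=p^2+\sqrt\alpha\int_{\R^3}\frac{dk}{|k|}\left(e^{-ik\cdot x}a_k+e^{ik\cdot x}a_k^*\right)+\mathsf N\,,
$$
where $\mathsf N$ is the number of phonons. The dilation $x\mapsto\alpha x$ described in \cite[Appendix A]{FS} takes $\mathsf H$, $\mathsf N$ and $p^2$ to $\alpha^2H$, $\alpha^2\N$ and $\alpha^2p^2$. It takes $\psi\otimes\Omega$ to the initial state of Theorem \ref{mainintro}. That theorem therefore states that
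$$
\frac{\alpha^2}{(\ln\alpha)^C}\leq\big\|\mathsf N^{1/2}e^{-it\mathsf H}(\psi\otimes\Omega)\big\|^2\leq C\alpha^2
$$
for every normalized $\psi\in H^1(\R^3)$, every $0<t<2\pi$ and all large $\alpha$, and likewise for the kinetic energy. In these units Theorem \ref{main}(a) covers bare electrons with kinetic energy up to $M^2\alpha^{2/3}$. Up to powers of $\ln\ln\alpha$ the seed has width $\alpha^{-1/3}$, and the polaron that grows out of it has width of order $\alpha^{-1}$.


\end{document}
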